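\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\let\mc\mathcal
\let\phi\varphi
\let\om\omega
\let\la\lambda
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Frobenius structures on equations of KZ type]
{Frobenius structures on equations of KZ type with periodic monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider flat systems $dI=\sum_i A_i(h)\,d\log f_i\cdot I$ whose residues depend
linearly on parameters $h$. The KZ, Casimir and Dunkl equations have this form. By the
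Kohno--Drinfeld theorem and its analogs, the traces of their complex monodromy are
periodic functions of $h$.

We prove that this periodicity alone produces an overconvergent Frobenius
transformation at every prime of good reduction. We assume neither an integral
representation of solutions nor rigidity. For semisimple systems the transformation is
analytic in the $p$-adic parameters. For rational parameters, every composition factor
of every periodic system is a pure overconvergent $F$-isocrystal. Consequently it has
$\ell$-adic companions, and it has a nonzero $p$-adic invariant subbundle generated by
solutions modulo $p^s$ for every $s$. In an asymptotic zone with simple spectrum we
determine the Frobenius matrix up to a scalar.
\end{abstract}

\keywords{KZ equations, periodic pencils, Frobenius transformations, $F$-isocrystals,
unit roots}
\subjclass[2020]{12H25 (14F30, 32G34, 33C70)}

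\maketitle

\setcounter{tocdepth}{1}
{\small\tableofcontents\par}

\section{Introduction}

\noindent{\bf 1.1.}
In \cite{V} Varchenko studied the KZ equations with hyperelliptic solutions modulo
$p^s$ and in the limit $s\to\infty$. In the appendix to \cite{V}, Sperber and Varchenko
showed that in genus one the limit is governed by Dwork's theory \cite{Dw1}. The
equations have a Frobenius transformation and an invariant subbundle, which does not
exist over $\C$ and which carries the unit roots. This picture was extended to all
genera in \cite{VZ,VV}. The paper \cite{VV} poses the general project of relating
arbitrary KZ equations to $F$-crystals.

The program of \cite{V} asks how properties of complex solutions show up in arithmetic.
The best known such property is the Kohno--Drinfeld theorem \cite{Ko,Dr}. It says that
the monodromy of the KZ equations comes from a quantum group, and so depends on the
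parameter of the equations only through its exponential. We show that this property is
by itself enough to produce the Frobenius transformation.

\medskip\noindent{\bf 1.2.}
Let $f_1,\dots,f_k$ be polynomials in $z=(z_1,\dots,z_n)$. Consider flat connections
\begin{equation}\label{pencil}
\nabla_h=d-\sum_{i=1}^k A_i(h)\,\frac{df_i}{f_i}\,,
\end{equation}
where the matrices $A_i(h)$ do not depend on $z$ and are linear in $h=(h_1,\dots,h_m)$.
We call this pencil \emph{periodic} if the traces of its complex monodromy are invariant
under translation of $h$ by $\Z^m$. This is a slightly weaker form of a notion of
Etingof and Varchenko \cite{EV1}. They showed that the KZ, Casimir and Dunkl
connections and many equivariant quantum connections are periodic.

Suppose that the hypersurface $f_1\cdots f_k=0$ has good reduction over a field $\F_q$
of characteristic $p$. For a hypersurface defined over a number field this holds at
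almost all primes. For the KZ equations it holds for all $p$, with $q=p$. Let $\phi$ be
the map $z_i\mapsto z_i^q$. Our main results on periodic pencils are the following.

\begin{enumerate}
\item[(i)] If $m=1$ and the residues generate a semisimple algebra, then there is an
invertible matrix $F(h,z)$, analytic near $h=0$ and overconvergent in $z$, such that
\[
I(z)\ \mapsto\ F(h,z)\,I(z^q)
\]
takes solutions of $\nabla_h$ to solutions of $\nabla_{qh}$. For all $h,h'\in\Z_p$ with
$qh'-h\in\Z$ we get $\phi^*\nabla_{h'}\cong\nabla_h$, unless $h$ lies in one of finitely
many classes in $\Q/\Z$. See Theorem \ref{thm one}, and Corollary \ref{cor many} for
$m>1$.
\item[(ii)] For every periodic pencil and every rational $h$ with denominator prime to
$p$, each composition factor of $\nabla_h$ is an irreducible overconvergent
$F$-isocrystal. After normalization its Frobenius eigenvalues are Weil numbers. See
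Theorem \ref{thm rat} and Corollary \ref{cor weil}.
\end{enumerate}
For pencils with integer exponents, periodicity is also necessary for Frobenius
transformations of this kind. So if they exist at one good prime, then they exist at
all good primes, see Proposition \ref{prop conv}.

\medskip\noindent{\bf 1.3.}
Etingof and Varchenko proved in \cite{EV2} that periodic pencils have nilpotent
$p$-curvature at rational $h$ for almost all $p$. The Andr\'e--Bombieri--Dwork
conjecture then predicts that their composition factors come from geometry, and in
particular have Frobenius structures. Statement (ii) proves the latter prediction for
all pencils \eqref{pencil}. We do not prove geometric origin in characteristic zero.

Earlier constructions of Frobenius structures rest on one of two inputs. The first is a
cohomological description of the equation. For hypergeometric equations it gives a
Frobenius matrix analytic in the exponents. This is Dwork's Boyarsky principle, see
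\cite{Dw2,Ke4}. For quantum connections see \cite{Sm,BPS}. For the KZ equations at
rational level a cohomological description is given in \cite{SV,BFM}. The second input
is rigidity, see \cite{EG,VM}. As noted in \cite{EV2}, it applies to rational Dunkl
connections with nonsingular rational parameters, at almost all primes. Our theorems use
neither input. They hold at every good prime and include irrational $p$-adic parameters.
In Dwork's terms, we show that contiguity relations imply the Boyarsky principle.

\medskip\noindent{\bf 1.4.}
In rank one the solution is $f(z)^h$, and $F=(f(z)^q/f(z^q))^h$. In higher rank,
$\phi^*\nabla_h$ is equivalent for small $h$ to a system with constant residues
$qA_i(h)+O(h^2)$. The problem is to remove all higher order terms by a conjugation.

We pull $\nabla_{q^sh}$ back through the inverse of Frobenius $s$ times and let
$s\to\infty$. The limit is an analytic family of connections which has a Frobenius
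transformation by construction and inherits periodicity. At the points $h=N/(q^a-1)$ it
is therefore an $F$-isocrystal $M$. The leading term of the convergence to the limit is
a class in $H^1(\operatorname{End}M)$, and Frobenius multiplies this class by a negative
power of $q$. By the theory of weights the class is zero. Hence the limit family is the
original pencil.

The use of weights to rule out deformations goes back to Deligne \cite{De3}, see also
Litt \cite{Li}. The action of Frobenius on a space of connections is used, for example,
in \cite{EG}. The deep input of our proof is Abe's purity theorem \cite{Ab}.

\medskip\noindent{\bf 1.5.}
Section \ref{sec eq} contains definitions and examples, and Section \ref{sec cx}
contains elementary consequences of periodicity. In Section \ref{sec fr} we construct
the action of Frobenius on residues. Section \ref{sec wt} gives the weight argument,
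which is applied to the $p$-adic limit in Section \ref{sec lim}. The main theorems are
deduced in Section \ref{sec main}. Section \ref{sec dw} treats asymptotic zones and
invariant subbundles.

\section{Equations of KZ type}\label{sec eq}

\subsection{Notation}
Let $p$ be any prime, $q$ a power of $p$, and $W$ the ring of Witt vectors of $\F_q$.
Let $K\supset W$ be a finite extension of $\Q_p$, which we enlarge when convenient. The
words irreducible, semisimple and composition factor refer to coefficients in $\bar K$.
Fix an isomorphism $\bar K\cong\C$. Denote $\Z_{(p)}=\Q\cap\Z_p$.

Let $f_1,\dots,f_k\in W[z]$ be irreducible over $\bar K$. Put $f=f_1\cdots f_k$ and
$X=\operatorname{Spec}W[z,1/f]$. For a tuple $B=(B_1,\dots,B_k)$ of $r\times r$-matrices
put
\[
\om_B=\sum_i B_i\,\frac{df_i}{f_i}\,,\qquad \nabla_B=d-\om_B\,.
\]
The tuples with flat $\nabla_B$ form the cone $Z=\{B\mid\om_B\wedge\om_B=0\}$, which we
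take with its reduced structure. A tuple is \emph{irreducible} or \emph{semisimple} if
$\bar K^r$ has that property as a module over the algebra generated by the $B_i$.

A \emph{morphism} from $d-\om$ to $d-\om'$ is a matrix $g$ with $dg=\om'g-g\om$. It is
\emph{rational} if its entries lie in $K[z,1/f]$.

A function is \emph{overconvergent} if it is analytic on a domain
\begin{equation}\label{domain}
\{z\ \mid\ |z_i|\le1/\rho\ \text{ for all }i,\ \ |f(z)|\ge\rho\}
\end{equation}
with $\rho<1$. For functions that also depend analytically on parameters, we require
$\rho$ to be independent of the parameters. Let $R$ be the ring of overconvergent
functions. The map $\phi:z_i\mapsto z_i^q$ acts on $R$ and is $K$-linear.

Finitely generated $R$-modules with flat connection are projective and form an abelian
category whose objects have finite length. Such a module $M$ with an isomorphism
$\phi^{a*}M\cong M$ is an overconvergent $F$-isocrystal, and its de Rham cohomology is
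its rigid cohomology, see \cite[Chapter 8]{LS}.

\subsection{Good reduction}
Throughout the paper we assume that $X$ has \emph{good reduction}, which means the
following.
\begin{enumerate}
\item[(a)] The reduction of $f$ modulo $p$ is squarefree and has the same degree as $f$.
\item[(b)] A sequence of blow-ups of $\PP^n_W$, with centers smooth over $W$ and
disjoint from $X$, gives a scheme $\bar X$ in which $D=\bar X-X$ is a relative divisor
with simple normal crossings.
\end{enumerate}
If $f$ is squarefree and defined over a number field, then these conditions hold at
almost all primes by resolution of singularities. For a hyperplane arrangement they hold
whenever reduction does not change the intersection lattice of its projective closure,
by the construction in \cite{DP}.

By (b) we have $H^1(\bar X_{\F_q},\mc O)=0$. Global logarithmic $1$-forms on
$(\bar X_K,D_K)$ inject into $H^1(X(\C),\C)$, see \cite{De2}. Hence the forms
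$df_i/f_i$ are a basis of the space of such forms.

The residue of $\om_B$ along a component $D_j$ of $D$ is the constant matrix
$\Res_jB=\sum_i\operatorname{ord}_{D_j}(f_i)B_i$. Each $B_i$ is one of these residues.
We call $B$ and $B'$ \emph{isospectral} if $\Res_jB$ and $\Res_jB'$ have the same
characteristic polynomial for every $j$.

\begin{lem}\label{lem pole}
If a rational morphism $\nabla_B\to\nabla_{B'}$ has a pole of order $d>0$ along $D_j$,
then $d$ is the difference of an eigenvalue of $\Res_jB$ and an eigenvalue of
$\Res_jB'$.
\end{lem}

\begin{proof}
The leading coefficient $g_0\neq0$ satisfies $-d\cdot g_0=(\Res_jB')g_0-g_0\Res_jB$.
\end{proof}

\subsection{A line}
By (a) and Bertini's theorem, after enlarging $K$ we can choose an affine line over the
integers of $K$ on which $f$ has $\deg f$ integral roots with distinct reductions. Let
$X'$ be its intersection with $X$, and $R'$ the ring of overconvergent functions on
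$X'$.

The restriction of $\nabla_B$ to $X'$ is a Fuchsian system. Its singular points,
including $\infty$, lie in distinct residue discs. Its residues are among the $\Res_jB$
and include every $B_i$. The line is transversal to $\PP^n-X$, so by the
Zariski--Lefschetz theorem
\begin{equation}\label{lef}
\pi_1(X'(\C))\to\pi_1(X(\C))\quad\text{is surjective.}
\end{equation}

\subsection{Periodic pencils}
A \emph{pencil} is a linear map $h\mapsto A(h)$ from $m$-dimensional space to $Z$,
defined over $K$. We write $\nabla_h=\nabla_{A(h)}$ and let $\rho_h$ be its complex
monodromy representation. The pencil is \emph{periodic} if
\[
\tr\rho_{h+\la}=\tr\rho_h\qquad\text{for all }h\in\C^m,\ \la\in\Z^m.
\]
By the Riemann--Hilbert correspondence \cite{De1}, this means that the algebraic
connections $\nabla_h$ and $\nabla_{h+\la}$ have the same composition factors. So the
condition does not depend on the isomorphism $\bar K\cong\C$. A tuple $A\in Z$ is
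\emph{periodic} if the one-parameter pencil $hA$ is periodic.

\subsection{Examples}\label{sec ex}
Let $V_1,\dots,V_n$ be finite-dimensional modules over a simple Lie algebra, and let
$\Omega_{ij}$ be the Casimir operator acting in the factors $i,j$ of their tensor
product. The KZ connection is
\[
d-\frac1\kappa\sum_{i<j}\Omega_{ij}\,d\log(z_i-z_j).
\]
By the Kohno--Drinfeld theorem its monodromy traces are Laurent polynomials in
$e^{2\pi i/(N\kappa)}$ for some positive integer $N$. So the tuple $(N\Omega_{ij})$ is
periodic, with $h=1/(N\kappa)$. It is semisimple, since the $\Omega_{ij}$ are Hermitian.
The reduction is good for every $p$, with $q=p$. The same is true on each space of
singular vectors of a given weight. In the normalization of \cite{V} one has $N=1$ and
$h=1/2$.

The trigonometric KZ connections, and the rational and trigonometric Casimir and Dunkl
connections, also have the form \eqref{pencil}. They are periodic by
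\cite[Section 5]{EV1}. So are the equivariant quantum connections of conical symplectic
resolutions that have this form, see \cite[Section 3.5]{EV1}.

\section{Complex monodromy}\label{sec cx}

\begin{lem}\label{lem int}
If $A$ is periodic, then all $\Res_jA$ have integer eigenvalues.
\end{lem}

\begin{proof}
The trace of the monodromy around $D_j$ is $\sum_e\exp(2\pi ihe)$, where $e$ runs
through the eigenvalues. Distinct exponentials are linearly independent, so this sum has
period $1$ only if every $e$ is an integer.
\end{proof}

Suppose that all residues of $A$ have integer eigenvalues. Let $\nu(A)-1$ be the sum of
the absolute values of the eigenvalues at all singular points of $X'$. We call $h$
\emph{nonresonant} if $\nu h\notin\Z$ for $\nu=1,\dots,\nu(A)$. The resonant values form
finitely many classes in $\Q/\Z$. A value that is nonresonant for $A$ is nonresonant for
each composition factor of $A$.

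\begin{lem}\label{lem irr}
Let $h$ be nonresonant, and let $B\in Z$ be irreducible and isospectral to $hA$. Then the
algebraic connection $\nabla_B$ is irreducible on $X'$, and hence on $X$.
\end{lem}

\begin{proof}
A subconnection extends to a subbundle of the trivial bundle on $\PP^1$. Its degree is
the sum of the traces of the residues of $\om_B$ on it, and so equals $\nu h$ with
$\nu\in\Z$, $|\nu|<\nu(A)$. Hence $\nu=0$. A subbundle of degree zero of a trivial bundle
is constant. So it is given by a subspace invariant under all $B_i$.
\end{proof}

\begin{lem}\label{lem fac}
Let $A$ be periodic, with composition factors $A^1,\dots,A^l$. Then there is a positive
integer $N$ such that all tuples $NA^i$ are periodic.
\end{lem}

\begin{proof}
Let $\chi^i_h$ be the monodromy character of $\nabla_{hA^i}$. For nonresonant $h$ these
characters are irreducible by Lemma \ref{lem irr}. So $\chi^i_{h+1}=\chi^{\pi(i)}_h$ for
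a permutation $\pi$. One permutation serves uncountably many $h\in\C$, and then it serves
all $h$ by analyticity. Take $N$ to be its order.
\end{proof}

\section{Frobenius map on residues}\label{sec fr}

Periodicity is not used in this section. Let $Z_0\subset Z$ be the affinoid
$\|B\|\le|p|$. Let $\Lambda$ be the ring of restrictions to $Z_0$ of convergent power
series in the entries of $B/p$ with integral coefficients. It is $p$-adically complete
and torsion free.

\subsection{Parallel transport}
Cover the special fiber of $\bar X$ by finitely many affine open sets $U_a$ with \'etale
coordinates $t_1,\dots,t_n$, such that $D\cap U_a$ is the divisor of $t_1\cdots t_n$.
Some $t_i$ may be invertible. Let $\mc O_a$ and $\mc O_{ab}$ be the $p$-adic completions
of the rings of functions on $U_a$ and $U_a\cap U_b$.

Let $\phi_a$ be the $W$-linear lift to $\mc O_a$ of the $q$-th power map for which
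$\phi_a^*t_i=t_i^q$. Locally on an overlap, $t_i$ is a unit or a unit times a coordinate
of $U_b$. Therefore
\begin{equation}\label{lifts}
\phi_b^*t_i/\phi_a^*t_i\in1+p\,\mc O_{ab}\,.
\end{equation}

Let $B\in Z_0$. Write $\om_B=\sum_iC_i\,dt_i/t_i$ and $\theta_i=t_i\,\partial/\partial t_i$.
The matrices $C_i$ are divisible by $p$. Every solution satisfies
$t^\nu\partial^\nu I=E_\nu I$, where
\[
E_0=1,\qquad E_{\nu+e_i}=(\theta_i-\nu_i)E_\nu+E_\nu C_i\,.
\]
Modulo $p$, any $p$ consecutive steps in the direction $i$ give the operator
$\theta_i^p-\theta_i=0$. So $E_\nu$ is divisible by $\prod_ip^{[\nu_i/p]}$, and
\begin{equation}\label{est}
\|E_\nu/\nu!\|\le p^{|\nu|/(p(p-1))}\le p^{|\nu|/2}.
\end{equation}

Call $x,y\in X(\bar K)$ \emph{close} if they have the same reduction in $\bar X$ and
$|t_i(y)/t_i(x)-1|\le|p|^{3/4}$ for all $i$. This is an equivalence relation, it does not
depend on the chart, and its classes are polydiscs. By \eqref{est} all solutions
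converge on each class. The parallel transport from $x$ to $y$ is
\begin{equation}\label{transport}
T(y,x)=\sum_\nu\Big(\frac{t(y)}{t(x)}-1\Big)^{\nu}\,\frac{E_\nu(x)}{\nu!}\,.
\end{equation}
It satisfies $T(w,y)T(y,x)=T(w,x)$ and commutes with morphisms.

\subsection{The map $\Phi$}

\begin{prop}\label{prop Phi}
There are an analytic map $\Phi:Z_0\to Z_0$ and an invertible matrix $\mc F(B,z)$,
analytic in $B$ and overconvergent in $z$, with the following properties.
\begin{enumerate}
\item[(i)] $\mc F(B,z)$ is a morphism $\phi^*\nabla_B\to\nabla_{\Phi(B)}$, and
$\mc F(0,z)=1$.
\item[(ii)] $\Phi(B)=qB+O(B^2)$, and $\Phi(B)$ is isospectral to $qB$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $T_{ab}(x)=T(\phi_a(x),\phi_b(x))$. This is a morphism
$\phi_b^*\nabla_B\to\phi_a^*\nabla_B$. By \eqref{lifts}--\eqref{transport} its entries
lie in $\mc O_{ab}\widehat\otimes_W\Lambda$, and $T_{ab}\equiv1$ modulo $p$. The matrices
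$T_{ab}$ form a cocycle.

Let $\varpi$ be a uniformizer of $K$. If a cocycle has the form $1+\varpi^jc_{ab}$ with
$j\ge1$, then $c_{ab}$ modulo $\varpi$ is an additive cocycle. It is a coboundary, since
$H^1(\bar X_{\F_q},\mc O)=0$. Successive approximation thus gives matrices
$P_a\in GL_r(\mc O_a\widehat\otimes\Lambda)$ with
\[
P_aT_{ab}=P_b\,.
\]
At $B=0$ they glue to a constant matrix. Multiplying on the left by its inverse, we may
assume that $P_a=1$ at $B=0$.

The forms $dP_a\,P_a^{-1}+P_a(\phi_a^*\om_B)P_a^{-1}$ glue to a matrix of global
logarithmic forms, which are algebraic by formal GAGA. This matrix defines a flat
connection, so it equals $\om_{\Phi(B)}$ for a unique $\Phi(B)\in Z$, analytic in $B$.
Taking residues gives
\[
\Res_j\Phi(B)=q\,P_a\,(\Res_jB)\,P_a^{-1}\quad\text{on }D_j\,.
\]
Since each $B_i$ is a residue, this proves (ii) and shows that $\Phi(Z_0)\subset Z_0$.

It remains to compare $\phi_a$ with $\phi$. Let $y$ run through a finite set of
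generators of the ring of functions on $U_a$. On the locus $|t_1\cdots t_n|=1$ of the
generic fiber of $\operatorname{Spf}\mc O_a$, the rational functions $\phi^*y-y^q$ and
$\phi^*t_i/t_i^q-1$ are regular and bounded by $|p|$. By the maximum principle they are
regular and bounded by $|p|^{3/4}$ on the locus $|t_1\cdots t_n|\ge\rho$ for some
$\rho<1$. There the points $\phi(x)$ and $\phi_a(x)$ are close, and we put
\begin{equation}\label{def F}
\mc F(B,x)=P_a(B,x)\,T(\phi_a(x),\phi(x)).
\end{equation}
These matrices agree on overlaps, and their domains cover a domain \eqref{domain}. This
proves (i).
\end{proof}

\subsection{Descent of morphisms}
The next lemma is a global form of the uniqueness of Frobenius antecedents, cf.\
\cite{CD}.

\begin{lem}\label{lem desc}
Let $B,B'\in Z_0(K)$. If there is a nonzero rational morphism
$g:\nabla_{\Phi(B)}\to\nabla_{\Phi(B')}$, then there is a nonzero rational morphism
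$\nabla_B\to\nabla_{B'}$.
\end{lem}

\begin{proof}
The matrix $g_a=P_a(B')^{-1}gP_a(B)$ is a morphism
$\phi_a^*\nabla_B\to\phi_a^*\nabla_{B'}$ with entries in
$\mc O_a[1/(t_1\cdots t_n)]\otimes K$. Since the coordinates are \'etale, it has a unique
expansion
\[
g_a=\sum_{0\le\nu_i<q}t^\nu\,\phi_a^*(g_{a,\nu})
\]
with $g_{a,\nu}$ over the same ring. The equation of a morphism becomes
\[
\nu_i\,g_{a,\nu}=-q\,(\theta_ig_{a,\nu}-C_i'g_{a,\nu}+g_{a,\nu}C_i).
\]
The $p$-adic norm of the right side is at most $|q|\,\|g_{a,\nu}\|$, while $|\nu_i|>|q|$
for $0<\nu_i<q$. So $g_{a,\nu}=0$ for $\nu\ne0$, and $g_{a,0}$ is a morphism
$\nabla_B\to\nabla_{B'}$.

On an overlap we have
\[
\phi_a^*(g_{a,0})\,T_{ab}(B)=T_{ab}(B')\,\phi_b^*(g_{b,0})=\phi_a^*(g_{b,0})\,T_{ab}(B).
\]
The first equality follows from the definition of $g_a$. The second holds because
parallel transport commutes with $g_{b,0}$. Hence $g_{a,0}=g_{b,0}$. The resulting matrix
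is meromorphic on $\bar X_K$ with poles on $D$, so it is rational by GAGA.
\end{proof}

\subsection{Linearization}
We use the classical construction of Koenigs.

\begin{lem}\label{lem lin}
There is an analytic automorphism $L$ of a neighborhood of $0$ in $Z$ such that
\[
L(\Phi(B))=qL(B),\qquad L(B)=B+O(B^2),
\]
and $L(B)$ is isospectral to $B$.
\end{lem}

\begin{proof}
Extend $\Phi$ to a power series on a ball in $\Mat_r^k$ with
$\|\Phi(B)-qB\|\le c\|B\|^2$. Restrict to a closed ball on which $c\|B\|<|q|$. There
$\|\Phi(B)\|=|q|\,\|B\|$, and
\[
\|q^{-s-1}\Phi^{s+1}(B)-q^{-s}\Phi^s(B)\|\le c\,|q|^{s-1}\|B\|^2 .
\]
So $L=\lim_{s\to\infty}q^{-s}\Phi^s$ exists. It differs from the identity by less than
the radius of the ball, hence is an automorphism of the ball.

Since $Z$ is a cone, $L$ maps $Z$ into $Z$. An automorphism of a Noetherian ring that
maps an ideal into itself maps it onto itself, so $L^{-1}$ also preserves $Z$.
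Isospectrality follows from Proposition \ref{prop Phi}(ii) by passing to the limit.
\end{proof}

\section{Weights}\label{sec wt}

\subsection{Invariant subspaces on the line}
A system on $X'$ is \emph{solvable} if its solutions converge in the generic unit disc.
Overconvergent isocrystals are solvable, and so are extensions of solvable systems.

We use Christol's transfer theorem \cite[Theorem 13.7.1]{Ke2} in the following form. Let
$C(v)$ be analytic for $|v|<1$, with $C(0)$ nilpotent, and suppose that the system
$v\,dI/dv=C(v)I$ is solvable at the boundary of the disc. Then an invertible matrix
analytic for $|v|<1$ transforms this system to $v\,dI/dv=C(0)I$.

\begin{lem}\label{lem alg}
Consider a solvable Fuchsian system on $X'$ with exponents in $\Z_{(p)}$. Every invariant
subspace over the fraction field of $R'$ is spanned by vectors of rational functions.
\end{lem}

\begin{proof}
The ratios of the Pl\"ucker coordinates of the subspace are meromorphic outside some
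closed discs of radius less than $1$ around the singular points. It suffices to extend
them meromorphically to each singular residue disc $|t|<1$.

Substitute $t=v^d$, where $d$ is prime to $p$ and clears the denominators of the
exponents. Shearing transformations make the residue nilpotent. By the transfer theorem,
a matrix meromorphic for $|v|<1$ then transforms the system to $v\,dI/dv=C_0I$ with
$C_0$ constant and nilpotent.

Let $\mc L$ be the field of meromorphic functions on an annulus $\rho<|v|<1$. The form
$dv/v$ has no primitive in $\mc L$. So we can adjoin a transcendental element $\log v$,
and the constants of $\mc L(\log v)$ are $K$. Over this field the transformed subspace is
spanned by $\exp(C_0\log v)V$ for a constant subspace $V$. Its Pl\"ucker ratios lie in
$\mc L\cap K(\log v)=K$. Hence the original ratios are meromorphic for $|v|<1$. They are
functions of $v^d$ on the annulus, and so are meromorphic for $|t|<1$.
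\end{proof}

\subsection{Vanishing of deformations}
We need the following known result.

\begin{thm}[Abe, Kedlaya]\label{thm wt}
Let $M$ be an irreducible overconvergent $F$-isocrystal with coefficients in $\bar\Q_p$
on a smooth curve over $\F_Q$. Then the eigenvalues of Frobenius on
$H^1_{\rm rig}(\operatorname{End}M)$ have complex absolute value at least $Q^{1/2}$.
\end{thm}

Indeed, a constant twist of $M$ has determinant of finite order and is pure of weight
$0$, see \cite[Section 4]{Ab} and \cite{Ke3}. So $\operatorname{End}M$ is pure of weight
$0$, and its $H^1$ has weights at least $1$ by \cite[Theorem 5.3.2]{Ke1}. Here Frobenius
acts by pullback of forms, so that it multiplies $dt/t$ by $Q$.

\begin{prop}\label{prop van}
Let the residues of $A$ have integer eigenvalues, and let $h_0\in\Z_{(p)}$ be
nonresonant. Let $B\in Z(K)$ be irreducible and isospectral to $h_0A$. Let $Q=q^a$ be
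such that $\F_Q$ contains the residue field of $K$, and let
$H:\phi^{a*}\nabla_B\to\nabla_B$ be an isomorphism over $R$.

Suppose that a tuple $\xi$ satisfies $\om_B\wedge\om_\xi+\om_\xi\wedge\om_B=0$ and
\begin{equation}\label{eigen}
\om_\xi-Q^{e}H(\phi^{a*}\om_\xi)H^{-1}=dU-[\om_B,U]
\end{equation}
for some integer $e\ge1$ and some $U\in\Mat_r(R)$. Then there is a constant matrix $C$
with $\xi_i=[C,B_i]$ for all $i$.
\end{prop}

\begin{proof}
The pair $M=(\nabla_B,H)$ is an overconvergent $F$-isocrystal. Its restriction $M'$ to
$X'$ is irreducible by Lemmas \ref{lem irr} and \ref{lem alg}. The form $\om_\xi$ defines
a class in $H^1_{\rm rig}(\operatorname{End}M)$. By \eqref{eigen}, Frobenius multiplies
this class by $Q^{-e}$. Restriction to $X'$ commutes with Frobenius, so the restricted
class is zero by Theorem \ref{thm wt}. Thus on $X'$ we have
\begin{equation}\label{cob}
\om_\xi=dC-[\om_B,C],\qquad C\in\Mat_r(R').
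\end{equation}

Consider the Fuchsian system of rank $2r$ on $X'$ with connection form
$\left(\begin{smallmatrix}\om_B&\om_\xi\\0&\om_B\end{smallmatrix}\right)$. It is solvable
and has exponents in $\Z h_0$. By \eqref{cob} the columns of
$\left(\begin{smallmatrix}C\\1\end{smallmatrix}\right)$ span an invariant subspace. So
$C$ is rational by Lemma \ref{lem alg}.

By \eqref{cob}, $C$ can have poles only at the singular points, and the order of a pole
is a difference of two exponents of $\nabla_B$ at that point. Such a difference has the
form $\nu h_0$ with $|\nu|<\nu(A)$, and is not a positive integer. Hence $C$ is constant.
Taking residues in \eqref{cob} gives $\xi_i=[C,B_i]$.
\end{proof}

\section{$p$-Adic limit}\label{sec lim}

For $A\in Z(K)$ and small $h$ put $G(h)=L^{-1}(hA)$. Then
\begin{equation}\label{G}
\Phi(G(h))=G(qh),\qquad G(h)=\lim_{s\to\infty}\Phi^{-s}(q^shA).
\end{equation}
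The next theorem is the main step of the paper.

\begin{thm}\label{thm key}
Let $A$ be semisimple and periodic. Then there is a matrix $c(h)$, analytic near $0$,
such that $c(0)=1$ and $G(h)=c(h)\,hA\,c(h)^{-1}$.
\end{thm}

\begin{proof}
\emph{Step 1. Reduction to an irreducible tuple.}
The map $\Phi$ depends on the choice of the matrices $P_a$. Any two choices differ by a
left factor that depends only on $B$, is analytic, and equals $1$ at $B=0$. For a block
diagonal $B$, the direct sum of the matrices $P_a$ of the blocks is one such choice.
Likewise $gP_a(B)g^{-1}$ is a choice for $gBg^{-1}$. So $\Phi$ commutes with direct sums
and with conjugations, up to conjugation by an analytic matrix equal to $1$ at $B=0$.

Write $B(h)\approx B'(h)$ if two germs of curves in $Z$ through $0$ are conjugate by an
analytic matrix equal to $1$ at $h=0$. We have just seen that $\Phi$ preserves this
relation. We claim that
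\begin{equation}\label{equiv}
G(h)\approx hA\quad\Longleftrightarrow\quad\Phi(hA)\approx qhA .
\end{equation}
The implication from left to right follows from \eqref{G}.

For the converse we may assume $A\ne0$. We construct $c(h)$ modulo all powers of $h$.
Suppose that $B(h)\approx hA$ and $L(B(h))=hA+h^\mu\eta+O(h^{\mu+1})$ with $\mu\ge2$.
Then
\[
L(\Phi(B(h)))-L(B(qh))=(q-q^\mu)h^\mu\eta+O(h^{\mu+1}).
\]
The curves $\Phi(B(h))/(qh)$ and $B(qh)/(qh)$ lie in the conjugacy class of $A$, which is
smooth, and they agree modulo $h^{\mu-1}$. So $\eta$ is tangent to this class at $A$,
that is,
\begin{equation}\label{goal}
\eta=[C,A]\quad\text{for a constant matrix }C.
\end{equation}
Conjugating $B(h)$ by $1-h^{\mu-1}C$ now increases $\mu$. Thus the linear system
$c(h)\,hA=G(h)c(h)$, $c(0)=1$, is solvable modulo every power of $h$. Convergent power
series form a discrete valuation ring, so by Krull's theorem the system has a convergent
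solution. This proves \eqref{equiv}.

The right side of \eqref{equiv} passes to direct sums, and is invariant under
conjugation and rescaling of $A$. By Lemma \ref{lem fac} we may therefore assume that $A$
is irreducible and periodic. By the induction just described, it is enough to prove the
following statement.

\smallskip
\emph{If $B(h)\approx hA$ and $L(B(h))=hA+h^\mu\eta+O(h^{\mu+1})$ with $\mu\ge2$, then
\eqref{goal} holds.}

\smallskip
\emph{Step 2. A family with two parameters.}
For a sufficiently small $\delta$ the formula
\[
\mc G(\tau,h)=L^{-1}\big(\tau^{-1}L(B(\tau h))\big)
\]
defines an analytic map from the polydisc $|\tau|\le1$, $|h|\le\delta$ to $Z_0$. By Lemma
\ref{lem lin}, the tuple $\mc G(\tau,h)$ is isospectral to $hA$, and
\begin{gather}
\Phi(\mc G(q\tau,h))=\mc G(\tau,qh),\qquad \mc G(1,h)=B(h),\label{scal}\\
\mc G(\tau,h)=G(h)+\tau^{\mu-1}\xi(h)+O(\tau^\mu),\qquad
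\xi(h)=h^\mu\eta+O(h^{\mu+1}).\label{expan}
\end{gather}
Irreducibility of a tuple is an open condition. So we may assume that $G(h)/h$ is
irreducible for $|h|\le\delta$.

Fix a power $N$ of $p$ with $|N|\le\delta$. Take any $Q=q^a$ such that $Q-1>\nu(A)$ and
$\F_Q$ contains the residue field of $K$. Put
\[
h_0=\frac N{Q-1}\,,\qquad h_1=Qh_0=h_0+N .
\]

\emph{Step 3. Periodicity passes to the limit.}
For every $s\ge0$ the number $q^sh_0$ has denominator $Q-1$, so it is nonresonant. By
Lemma \ref{lem irr} and periodicity, the connections $\nabla_{B(q^sh_1)}$ and
$\nabla_{B(q^sh_0)}$ are irreducible and rationally isomorphic. By \eqref{scal} we have
$\Phi^s(\mc G(q^s,h))=B(q^sh)$. Applying Lemma \ref{lem desc} $s$ times, we get a nonzero
rational morphism
\begin{equation}\label{mor}
\nabla_{\mc G(\tau,h_1)}\to\nabla_{\mc G(\tau,h_0)}
\end{equation}
for $\tau=q^s$.

By Lemma \ref{lem pole} and isospectrality, the orders of its poles are bounded
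independently of $s$. So all these morphisms lie in one finite-dimensional space of
matrices. On that space the equation of a morphism \eqref{mor} is a finite homogeneous
linear system, with coefficients analytic on the closed disc $|\tau|\le1$. It has a
nonzero solution for infinitely many $\tau$. Hence it has a nonzero solution $g(\tau)$
analytic in $\tau$. Dividing by a power of $\tau$, we may assume that $g(0)\ne0$. Then
$g(0)$ is an isomorphism, because $\nabla_{G(h_0)}$ is irreducible by Lemma
\ref{lem irr}.

\smallskip
\emph{Step 4. Weights.}
By \eqref{scal} we have $\Phi^a(\mc G(Q\tau,h_0))=\mc G(\tau,h_1)$. Apply Proposition
\ref{prop Phi}(i) $a$ times and compose with $g(\tau)$. This gives a morphism
\[
H(\tau)=\sum_jH_j\tau^j\ :\ \phi^{a*}\nabla_{\mc G(Q\tau,h_0)}\to\nabla_{\mc G(\tau,h_0)},
\]
where $H_j\in\Mat_r(R)$ and $H_0$ is invertible. Write $\om=\om_{G(h_0)}$ and
$\xi=\xi(h_0)$. By \eqref{expan}, the coefficients of $\tau^0$ and $\tau^{\mu-1}$ in the
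equation of this morphism are
\begin{align*}
dH_0&=\om H_0-H_0\,\phi^{a*}\om,\\
dH_{\mu-1}&=\om H_{\mu-1}-H_{\mu-1}\,\phi^{a*}\om+\om_\xi H_0-Q^{\mu-1}H_0\,\phi^{a*}\om_\xi\,.
\end{align*}
So \eqref{eigen} holds with $B=G(h_0)$, $H=H_0$, $U=H_{\mu-1}H_0^{-1}$ and $e=\mu-1$. The
identity $\om\wedge\om_\xi+\om_\xi\wedge\om=0$ holds because $\mc G$ takes values in $Z$.
By Proposition \ref{prop van}, $\xi(h_0)=[C,G(h_0)]$ for a constant matrix $C$.

\smallskip
\emph{Step 5. Return to $h=0$.}
Let $C_1,\dots,C_{r^2-1}$ be a basis of the traceless matrices. The $r^2$ tuples
\[
[C_1,G(h)/h],\ \dots,\ [C_{r^2-1},G(h)/h],\ \ h^{-\mu}\xi(h)
\]
are analytic on the closed disc $|h|\le\delta$. By Step 4 they are linearly dependent at
infinitely many points $N/(Q-1)$ of this disc. Hence they are dependent at $h=0$. There
the first $r^2-1$ tuples are independent by Schur's lemma, and the last one is $\eta$.
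This proves \eqref{goal} and the theorem.
\end{proof}

\section{Frobenius transformations}\label{sec main}

\subsection{$p$-Adic parameters}

\begin{thm}\label{thm one}
Let $A$ be semisimple and periodic, and let $\nabla_h=\nabla_{hA}$.
\begin{enumerate}
\item[(i)] There is an isomorphism $F(h,z):\phi^*\nabla_h\to\nabla_{qh}$, analytic near
$h=0$ and overconvergent in $z$, with $F(0,z)=1$.
\item[(ii)] Let $h,h'\in\Z_p$ and $qh'-h\in\Z$. If $h$ is nonresonant, in particular if
$h$ is irrational, then $\phi^*\nabla_{h'}\cong\nabla_h$ over $R$.
\end{enumerate}
\end{thm}

\begin{proof}
For (i), use Theorem \ref{thm key} and \eqref{G}, and put
\begin{equation}\label{F}
F(h,z)=c(qh)^{-1}\,\mc F(G(h),z)\,c(h).
\end{equation}
In (ii) the number $h'$ is also nonresonant. At nonresonant values the connection is
semisimple by Lemma \ref{lem irr}, so its isomorphism class is invariant under integer
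shifts. Choose $N\in\Z$ such that $h'+N$ lies in the disc of (i). Then
\[
\phi^*\nabla_{h'}\cong\phi^*\nabla_{h'+N}\cong\nabla_{qh'+qN}\cong\nabla_h\,.\qedhere
\]
\end{proof}

By Section \ref{sec ex}, the theorem applies to the KZ equations for every simple Lie
algebra, all finite-dimensional modules and every prime $p$.

\begin{cor}\label{cor many}
Let $A(h)$ be a periodic pencil with $m$ parameters. Assume that $A(\la)$ is semisimple
for a Zariski dense set of $\la\in\Z^m$. Then there is a morphism
$F(h,z):\phi^*\nabla_h\to\nabla_{qh}$, analytic near $h=0$ and overconvergent in $z$,
which is invertible for $h$ outside a proper analytic subset.
\end{cor}

\begin{proof}
Put $G(h)=L^{-1}(A(h))$, and consider the linear system $cA(h)=G(h)c$ over the field of
meromorphic functions on a small polydisc. Outside the zero set of a nonzero minor
$\Delta(h)$, every solution at a point is the value of a meromorphic solution.

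Choose $\la$ such that $A(\la)$ is semisimple and the lowest homogeneous term of $\Delta$
is nonzero at $\la$. At small nonzero multiples of $\la$ we have $\Delta\ne0$, and the
system has an invertible solution by Theorem \ref{thm key}. So there is an analytic
solution $c(h)$ with $\det c\not\equiv0$. Use formula \eqref{F} multiplied by
$\det c(qh)$.
\end{proof}

\subsection{Rational parameters}
Write $M\sim M'$ if $M$ and $M'$ have the same composition factors over $R$. The next
theorem has no assumption of semisimplicity or nonresonance.

\begin{thm}\label{thm rat}
Let $\nabla_h$ be a periodic pencil and $h\in\Z_{(p)}^m$.
\begin{enumerate}
\item[(i)] If $h'\in\Z_{(p)}^m$ and $qh'-h\in\Z^m$, then $\phi^*\nabla_{h'}\sim\nabla_h$.
\item[(ii)] The composition factors of the algebraic connection $\nabla_h$ remain
irreducible over $R$. If $(q^a-1)h\in\Z^m$, then $\phi^{a*}$ permutes them. In
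particular, each of them is an overconvergent $F$-isocrystal for some power of $\phi$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Write $h'=x\la$ with $x\in\Z_{(p)}$ and $\la\in\Z^m$. The semisimplification $A$ of
$A(\la)$ is periodic. Choose $N\in\Z$ such that $x+N$ is small. Since $\phi^*$ is exact,
periodicity and Theorem \ref{thm one}(i) give
\[
\phi^*\nabla_{h'}\sim\phi^*\nabla_{(x+N)A}\cong\nabla_{q(x+N)A}\sim\nabla_{qh'}\sim\nabla_h\,.
\]

(ii) By (i) we have $\phi^{a*}\nabla_h\sim\nabla_h$. Comparing lengths, we see that
$\phi^{a*}$ takes the composition factors over $R$ to irreducible modules and permutes
them. So each of these factors is an overconvergent $F$-isocrystal, and $\nabla_h$ is
solvable on $X'$. Its exponents lie in $\Z_{(p)}$ by Lemma \ref{lem int}.

Take a composition series of the algebraic connection $\nabla_h$. It remains a
composition series on $X'$ by \eqref{lef}, and then over $R'$ by Lemma \ref{lem alg}.
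Hence it is a composition series over $R$.
\end{proof}

Deligne's conjecture on purity and $\ell$-adic companions is a theorem for irreducible
overconvergent $F$-isocrystals, see \cite{Ab,AE,Ke3}. It gives the following corollary.

\begin{cor}\label{cor weil}
Let $M$ be a composition factor in Theorem \ref{thm rat}. Multiply its Frobenius
structure by a constant so that $\det M$ has finite order. Then the characteristic
polynomials of Frobenius at all closed points have coefficients in one number field, and
their roots have absolute value $1$ in every complex embedding. For every prime
$\ell\ne p$ they are the characteristic polynomials of Frobenius of an irreducible lisse
$\ell$-adic sheaf. \qed
\end{cor}

\subsection{The converse}

\begin{prop}\label{prop conv}
Let $A(h)$ be a pencil such that the residues of $A(\la)$ have integer eigenvalues for
all $\la\in\Z^m$. If statement {\rm(i)} of Theorem \ref{thm rat} holds for all $h,h'$,
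then the pencil is periodic.
\end{prop}

\begin{proof}
Let $h\in\Z_{(p)}^m$ and $\la\in\Z^m$. Choose $h'\in\Z_{(p)}^m$ with $qh'-h\in\Z^m$. Then
$\nabla_h\sim\phi^*\nabla_{h'}\sim\nabla_{h+\la}$. Both connections are solvable on $X'$,
as in the proof of Theorem \ref{thm rat}(ii).

Apply Lemma \ref{lem alg} to $\nabla_h\oplus\nabla_{h+\la}$. It shows that the
composition factors over $R'$ are algebraic, and so are the graphs of isomorphisms
between them. By \eqref{lef} we get $\tr\rho_h=\tr\rho_{h+\la}$. This identity extends
from $\Z_{(p)}^m$ to $\C^m$ by analyticity.
\end{proof}

\section{Dwork's theory}\label{sec dw}

\subsection{Asymptotic zones}
Once the Frobenius matrix is known to be analytic in $h$, it can be computed by the
method of Boyarsky and Dwork \cite{Dw2}.

Let $A$ be irreducible and periodic. An \emph{asymptotic zone} is a $W$-point of
$\bar X$ at which $n$ components of $D$ meet. We may assume that it is the origin of a
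chart $U_a$. The residues $\Omega_1,\dots,\Omega_n$ of $A$ along these components
commute. Assume that they have simple joint spectrum, and work in their eigenbasis.
There is a unique formal fundamental solution
\[
Y(h,t)\,t^{h\Omega},\qquad t^{h\Omega}=\prod_it_i^{h\Omega_i},\qquad Y(h,0)=1,
\]
where $Y$ is a power series in $t$ with coefficients rational in $h$.

By \cite[Section 4.1]{EV1} there is an isomorphism $S(h):\nabla_h\to\nabla_{h+1}$,
rational in $h$ and $z$. The Laurent series $J=Y(h+1,t)^{-1}S(h)Y(h,t)$ satisfies
$\theta_iJ=(h+1)\Omega_iJ-hJ\Omega_i$. So $J=\sigma(h)\,t^\Omega$ for a diagonal matrix
$\sigma(h)$ of rational functions. Put
\[
\sigma_N(h)=\sigma(h)\,\sigma(h+1)\cdots\sigma(h+N-1).
\]
By \eqref{def F} and \eqref{F}, the Frobenius matrix for the lift $t_i\mapsto t_i^q$ is
$F_a(h,t)=c(qh)^{-1}P_a(G(h),t)\,c(h)$.

\begin{thm}\label{thm zone}
We have
\[
F_a(h,t)=Y(qh,t)\,\gamma(h)\,Y(h,t^q)^{-1},
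\]
where $\gamma(h)$ is diagonal and analytic near $0$. Up to a scalar function, $\gamma$ is
determined by its values at positive integers $N$ that are $p$-adically close to $0$.
These values are
\[
\gamma(N)=\lim_{h\to0}\ \sigma_{qN}(qh)\,\sigma_N(h)^{-1}\quad\text{in }PGL_r\,.
\]
\end{thm}

\begin{proof}
The series $\gamma=Y(qh,t)^{-1}F_a(h,t)Y(h,t^q)$ satisfies
$\theta_i\gamma=qh[\Omega_i,\gamma]$. So it is diagonal and independent of $t$. It equals
$F_a(h,0)$, hence is analytic in $h$, and $\gamma(0)=1$.

Put $S_N(h)=S(h+N-1)\cdots S(h)$. Both $F(h+N)\,\phi^*S_N(h)$ and $S_{qN}(qh)F(h)$ are
isomorphisms $\phi^*\nabla_h\to\nabla_{qh+qN}$. For nonresonant $h\in\Z_{(p)}$ the target
is irreducible over $R$, by Lemma \ref{lem irr} and Theorem \ref{thm rat}. So the two
isomorphisms are proportional for infinitely many $h$, and hence identically.

Parallel transport commutes with morphisms, so the same holds with $F_a,\phi_a$ in place
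of $F,\phi$. Multiplying on the right by $Y(h,t^q)$, we find that
$\gamma(h+N)\sigma_N(h)$ and $\sigma_{qN}(qh)\gamma(h)$ are proportional. Let $h\to0$.
\end{proof}

For example, let $q=p$. Suppose that the ratio of two entries of $\sigma_N(h)$ is
$\prod_l\big(\Gamma(d_l(h+N))/\Gamma(d_lh)\big)^{\epsilon_l}$, with integers $d_l>0$ and
$\epsilon_l$ such that $\sum_l\epsilon_ld_l=0$. The identity
$(pj)!/j!=(-1)^{pj}p^j\,\Gamma_p(pj)$ shows that the corresponding ratio of entries of
$\gamma(h)$ is $\prod_l\Gamma_p(pd_lh)^{\epsilon_l}$, where $\Gamma_p$ is Morita's gamma
function.

\subsection{Invariant subbundles and solutions modulo $p^s$}
The remaining part of the picture in \cite{V} now follows from the general theory of
$F$-crystals. Let $M$ be a composition factor in Theorem \ref{thm rat}. Let
$H:\psi^*M\to M$ be its Frobenius structure, where $\psi(z)=z^Q$ is a power of $\phi$.

\begin{cor}\label{cor sub}
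Over the set of points whose reductions lie in a suitable dense open subset of
$X_{\F_Q}$, the connection $M$ has a nonzero invariant subbundle $\mc U$ with the
following properties.
\begin{enumerate}
\item[(i)] There is a lattice in $\mc U$ which for every $s$ has a basis of solutions
modulo $p^s$.
\item[(ii)] The local solutions lying in $\mc U$ are bounded on residue discs.
\item[(iii)] After $H$ is multiplied by a constant, the eigenvalues of Frobenius on $M$
at these points are $p$-adic integers, and the units among them are the eigenvalues on
$\mc U$.
\end{enumerate}
\end{cor}

\begin{proof}
The Newton polygon of $M$ is constant on a dense open set. Let $\mc U$ be the first step
of the slope filtration there \cite{Ka}, and scale $H$ so that $\mc U$ has slope $0$.
This gives (iii). A unit-root isocrystal has a lattice which is a unit-root crystal, and
the local solutions of such a crystal are integral, see \cite{Cr}. This gives (ii).

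After shrinking the open set, the lattice has a basis $u$ with $\nabla u=u\,\vartheta$
and $H\psi^*u=u\,C$, where $\vartheta$, $C$ and $C^{-1}$ are integral. The basis
\begin{equation}\label{prod}
u_s=u\,C(z)\,C(z^Q)\cdots C(z^{Q^{s-1}})
\end{equation}
is the image of $\psi^{s*}u$ under the $s$-th iterate of $H$. Hence
$\nabla u_s=u_s\,\psi^{s*}\vartheta$, and this is zero modulo $Q^s$.
\end{proof}

For the equations of \cite{V}, the subbundle $\mc U$ is the rank $g$ limit of the
$p^s$-hypergeometric solutions, by \cite{VV}. The product in \eqref{prod} is the
counterpart of the products of Cartier--Manin matrices in \cite[Section 8]{V}.

\subsection{Further directions}
We leave two problems open. The first is to show, for an arbitrary periodic pencil, that
the $\ell$-adic sheaves of Corollary \ref{cor weil} are the specializations of the
composition factors of $\rho_h$. The second is to extend Theorem \ref{thm rat} to
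periodic pencils on arbitrary smooth varieties and to the irregular pencils of
\cite{EV2}.

\end{document}
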